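# Diffusive limits of the infinite loops in quantum Heisenberg and XY models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin-½ Heisenberg antiferromagnet, the quantum XY model and the models between them are equivalent to gases of random loops. Long loops are predicted to be Brownian. We study the infinite loops on $\mathbb Z^d$, $d\ge3$, at every positive temperature with spontaneous magnetisation. We prove that a piece of length $t$ has end-to-end distance of order $\sqrt t$, and that every diffusive limit has independent increments, finite variance and a non-degenerate Gaussian part. Outside a set of scales of logarithmic density zero, the finite-dimensional distributions converge to those of isotropic Brownian motion. We do not remove the exceptional scales, and we do not prove that the diffusion constant, which lies between explicit bounds, converges.

**MSC2020:** 60K35, 82B10, 82B20, 60F05

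**Keywords:** quantum spin systems, random loops, reflection positivity, Lee–Yang theorem, Brownian motion

## 1 Summary of earlier work

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even and $d\ge3$, and put $V=L^d$. For $0\le u\le\frac12$ and $h\ge0$ consider the nearest-neighbour Hamiltonian

$$
\begin{aligned}
H&=-\sum_{\langle xy\rangle}\big(uT_{xy}+(1-u)Q_{xy}-1\big)-h\sum_x\sigma^1_x\\
&=-\frac12\sum_{\langle xy\rangle}\big(\sigma^1_x\sigma^1_y+(2u-1)\sigma^2_x\sigma^2_y+\sigma^3_x\sigma^3_y-1\big)-h\sum_x\sigma^1_x .
\end{aligned}\tag{1}
$$

The $\sigma^i$ are Pauli matrices, $T$ exchanges two spins, and $\langle a,b|Q|a',b'\rangle=\delta_{ab}\delta_{a'b'}$. The case $u=\frac12$ is the XY model, or the hard-core lattice Bose gas. After a rotation of one sublattice, $u=0$ is the Heisenberg antiferromagnet in a staggered field.

Ueltschi [1] combined representations of Tóth [2] and Aizenman–Nachtergaele [3] into a loop model for (1). Let $\mathbb T=\mathbb R/\beta\mathbb Z$. A *link* consists of an edge, a time in $\mathbb T$, and a type, *cross* or *bar*. Let $\nu$ give crosses the intensity $u\,d\tau$ and bars the intensity $(1-u)\,d\tau$ on each edge, and let $\rho$ be the corresponding Poisson process.

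A link configuration $\omega$ divides $\Lambda\times\mathbb T$ into loops. One moves vertically and jumps across each link encountered. A cross preserves the vertical direction and a bar reverses it. If $|\gamma|$ is the vertical length of a loop $\gamma$, then

$$
P_{L,h}(d\omega)=\frac1{Z_{L,h}}\prod_\gamma2\cosh(h|\gamma|)\,\rho(d\omega),
\qquad Z_{L,h}=\operatorname{tr}e^{-\beta H},\tag{2}
$$

is a probability measure.

The functions $f_L(h)=(\beta V)^{-1}\log Z_{L,h}$ are convex and 1-Lipschitz, and they converge to a function $f$. We write

$$
m_L(h)=f_L'(h),\qquad m=f'(0+).
$$

Reflection positivity gives $m>0$ for large $\beta$. This is due to Dyson–Lieb–Simon [4] and Kennedy–Lieb–Shastry [5], who built on Fröhlich–Simon–Spencer [6]. The corresponding theorem on macroscopic loops is in [1].

The long loops are expected to look like Brownian paths. Nahum et al. [7] obtain this from a sigma model. It is the analogue of Flory's hypothesis for polymer melts [8], and it accompanies the conjectured Poisson–Dirichlet law for loop lengths [9].

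The closest rigorous result is that of Elboim–Sly [10]. They couple the cycles of the interchange process to Brownian motion for $d\ge5$ and large $\beta$; see [11] for later work on that process. There the links are independent, whereas (2) has the non-local weight $2^{\#\text{loops}}$. I know of no earlier determination of the size exponent of the loops in (2).

We determine this exponent throughout the ordered phase and obtain Brownian motion at almost all scales. From now on $d,u,\beta$ are fixed and $m>0$. Constants $C$ depend only on $d$ and $\beta$.

## 2 Infinite loops

**Definition 1.** An *ordered loop state* is a local limit $P$ of measures $P_k=P_{L_k,h_k}$ such that

$$
h_k\downarrow0,\qquad h_kL_k^d\to\infty,\qquad m_{L_k}(h_k)\to m .
$$

We record some consequences.

- Local convergence means convergence for all bounded measurable functions of the links in a finite box. Adding a link multiplies the weight in (2) by a number in $[\frac12,2]$. Local densities are therefore uniformly integrable, and limit points exist. Every limit point taken in the usual order, first $L\to\infty$ and then $h\downarrow0$, is an ordered loop state.

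- $P$ is invariant under translations of $\mathbb Z^d\times\mathbb T$ and under the symmetries of the cube.

- The $j$-point intensities of links are at most $2^j\nu^{\otimes j}$. Thus links have distinct times, and the links in a short time interval do not percolate. A piece of loop of finite length consequently uses finitely many links.

- For a bounded set $B$ of links and $\varphi\ge0$ we have
$$E\int_B\varphi(\omega\cup\xi)\,\nu(d\xi)\le2E\big[|\omega\cap B|\,\varphi(\omega)\big].$$
This follows for $P_k$ from the Mecke formula and passes to the limit. Hence $P$ is *insertion tolerant*: a $P$-almost sure property of $\omega$ also holds for $\omega\cup\xi$, for $P\otimes\nu^{\otimes j}$-almost all $(\omega,\xi)$.

A *directed point* is a triple $z=(x,\tau,\varepsilon)$, where $\varepsilon=\pm1$ is a vertical direction. We write $\iota z$ for the reversed point and $dz$ for the product of counting and Lebesgue measures. Let $Z_s(z)$, $s\in\mathbb R$, be the directed point reached after length $s$ along the loop, and let $X_s(z)$ be its site. The sign

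$$
o(z)=\varepsilon(-1)^{x_1+\dots+x_d}
$$

is preserved at bars. For $u=0$ it is therefore constant along each directed loop.

Let $z_0=(0,0,\varepsilon)$ with $\varepsilon$ uniform. We shall see that its loop is infinite with probability $m$. Let $\widehat P$ be the law conditioned on this event, and put $X_s=X_s(z_0)$. The flow $Z_s$ preserves $dz$ and commutes with translations. By mass transport, the configuration seen from $Z_s(z_0)$ is stationary under $\widehat P$. In particular $X$ has stationary increments.

**Theorem 2.** *Let $d\ge3$, $0\le u\le\frac12$ and $m>0$, and let $P$ be an ordered loop state.*

*(a) Every sequence $t_n\to\infty$ has a subsequence along which $(t_n^{-1/2}X_{st_n})_{s\ge0}$ converges in finite-dimensional distributions to a Lévy process $Y$. Its exponent, defined by $Ee^{ip\cdot Y_s}=e^{-s\psi(p)}$, is real and satisfies*

$$
m|p|^2\le\psi(p)\le\frac2m|p|^2 .\tag{3}
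$$

*In particular,*

$$
\lim_{A\to\infty}\liminf_{t\to\infty}\widehat P\big(A^{-1}\sqrt t\le|X_t|\le A\sqrt t\big)=1 .\tag{4}
$$

*(b) There are a function $D(t)\in[m,2/m]$ and a set $\mathcal T\subset[1,\infty)$ with*

$$
\lim_{R\to\infty}\frac1{\log R}\int_{\mathcal T\cap[1,R]}\frac{dt}t=1
$$

*such that $\big(X_{st}/\sqrt{2D(t)t}\big)_{s\ge0}$ converges in finite-dimensional distributions to standard Brownian motion as $t\to\infty$ in $\mathcal T$.*

Section 3 shows that the Laplace transform of the displacement law is self-averaging. Section 4 deduces that past and future decouple, and Section 5 completes the proof.

## 3 The Laplace-transformed two-point function

For $z=(x,\tau,\varepsilon)$ on a loop of length $l\le\infty$ and $h>0$, put

$$
w_l(s)=\frac{he^{-2hs}}{1+e^{-2hl}},\qquad
F_{h,p}(z)=2\int_0^lw_l(s)\,e^{ip\cdot(X_s(z)-x)}\,ds .\tag{5}
$$

Then $|F_{h,p}|\le\tanh(hl)$. On an infinite loop, $F_{h,p}$ is the characteristic function of the displacement at an exponential time of rate $2h$.

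We write $[F]_r$ for the average of $F$ over the directed points with $x\in B_r=\{0,\dots,r-1\}^d$. For a function $v$ on sites, $A_rv(x)$ is its average over $x+B_r$.

### 3.1 Bounds on the mean

In the $\sigma^3$-basis, $\sigma^1+1$ is the matrix with all entries one. This gives the following extension $\mathbf P_{L,h}$ of (2). Add Poisson *marks* of rate $h$ on $\Lambda\times\mathbb T$. They cut the loops into segments, an unmarked loop counting as one segment. Take the counting measure on spins $\sigma=\pm1$ that are constant on segments, and normalise. A loop of length $l$ then has total weight

$$
e^{-hl}\Big(2+\sum_{j\ge1}\frac{(2hl)^j}{j!}\Big)=2\cosh(hl).
$$

Three facts follow from this expansion, conditionally on $\omega$.

- The expected number of marks is at most $2\beta hV$.
- The distance from $z$ to the next mark has sub-probability density $2w_l$.
- Two points at distance $s$ along a loop have spin correlation $h^{-1}(w_l(s)+w_l(l-s))\ge e^{-2hs}$. Points on different loops have correlation zero.

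Put $\Phi_x=\int_{\mathbb T}\sigma(x,\tau)\,d\tau$. For $p$ in the dual torus, the third fact gives

$$
E_{L,h}F_{h,p}(z_0)=\frac h{\beta V}\,\mathbf E_{L,h}\Big|\sum_xe^{ip\cdot x}\Phi_x\Big|^2 .\tag{6}
$$

Gaussian domination [4] states that, for real $v$,

$$
\operatorname{tr}\exp\Big(-\beta\big[H+\tfrac12\langle\sigma^3,-\Delta v\rangle+\tfrac14\langle v,-\Delta v\rangle\big]\Big)\le Z_{L,h}.
$$

It applies because the field term is real and the bond terms of $-H$ couple the real matrices $\sigma^1,\sigma^3,i\sigma^2$ with non-negative coefficients. This is where $u\le\frac12$ enters. Equivalently,

$$
\mathbf E_{L,h}\,e^{\langle g,\Phi\rangle}\le e^{\beta\langle g,(-\Delta)^{-1}g\rangle}
\qquad\text{for real }g\text{ with }\sum_xg_x=0 .\tag{7}
$$

For a lower bound take $A=\sum_xe^{ip\cdot x}\sigma^3_x$ and $M=\sum_xe^{ip\cdot x}\sigma^2_x$. The right side of (6) is $h(A,A)/V$, where $(A,A)=\int_0^\beta\langle A^*(\tau)A\rangle d\tau$ is the Duhamel product. Bogoliubov's inequality reads

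$$
|\langle[M^*,A]\rangle|^2\le(A,A)\,\langle[M^*,[H,M]]\rangle .
$$

Its left side is $4V^2m_L(h)^2$. In the double commutator the field contributes $4hVm_L(h)$, and a bond contributes

$$
2|e^{ip\cdot x}-e^{ip\cdot y}|^2\,\langle\sigma^1_x\sigma^1_y+\sigma^3_x\sigma^3_y\rangle\le4|e^{ip\cdot x}-e^{ip\cdot y}|^2 .
$$

With $\mathcal E(p)=2\sum_i(1-\cos p_i)$, this and (7) yield

$$
\frac{h\,m_L(h)^2}{h\,m_L(h)+\mathcal E(p)}\le E_{L,h}F_{h,p}(z_0)\le\frac{2h}{\mathcal E(p)} .\tag{8}
$$

At $p=0$ the middle term equals $m_L(h)$.

We also need that single loops are sparse. Let $z,z'$ be independent and uniform over $B_r$, and let $\hat A_r$ be the Fourier multiplier of $A_r$. The bound $e^{-2h_ks}$ on spin correlations gives

$$
P(z,z'\text{ lie on one loop})\le\liminf_k\beta^{-2}\mathbf E_{L_k,h_k}|A_r\Phi(0)|^2
\le C\int_{[-\pi,\pi]^d}\frac{|\hat A_r(q)|^2}{\mathcal E(q)}\,dq .\tag{9}
$$

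The zero mode drops out because $h_kL_k^d\to\infty$. Since $d\ge3$, the right side tends to zero as $r\to\infty$.

### 3.2 Transfer to the ordered state

Fix $0<h\le1$, and write $V=L_k^d$ and $N=\beta hV$. Convexity of $\log\cosh$ bounds the relative entropy by

$$
\operatorname{Ent}(P_k|P_{L_k,h})\le\beta V\big[f_{L_k}(h)-f_{L_k}(h_k)-(h-h_k)m_{L_k}(h_k)\big].
$$

Therefore

$$
\limsup_k\frac{\operatorname{Ent}(P_k|P_{L_k,h})}N\le\eta(h):=\frac{f(h)-f(0)}h-m,
\qquad\lim_{h\downarrow0}\eta(h)=0 .\tag{10}
$$

For a function $c(x,\varepsilon)$, regarded also as a function of directed points, define

$$
Kc(x,\varepsilon)=\int_{\mathbb T}d\tau\int_0^lw_l(s)\,c\big(\iota Z_s(x,\tau,\varepsilon)\big)\,ds,
\qquad\bar Kc(x)=\sum_\varepsilon Kc(x,\varepsilon).
$$

The random matrix $K$ is symmetric, because $(z,s)\mapsto(\iota Z_s(z),s)$ is a measure-preserving involution. We use two estimates for real $c$ with $|c|\le1$.

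The first concerns $q_c=\frac h2\langle c,Kc\rangle$. Corollary 6 in the Appendix states that

$$
E_{L,h}\exp\big(s(q_c-E_{L,h}q_c)\big)\le e^{8Ns^2},\qquad|s|\le\tfrac12 .
$$

Recall the entropy inequality $E'U\le\operatorname{Ent}(P'|P'')+\log E''e^U$. For a finite family $\mathcal C$ of such functions and $0<s\le\frac12$, it gives

$$
E_k\max_{c\in\mathcal C}|q_c-E_{L_k,h}q_c|
\le\frac{\operatorname{Ent}(P_k|P_{L_k,h})+\log(2|\mathcal C|)}s+8Ns .\tag{11}
$$

The second says that $\bar Kc$ varies slowly. Let $\Pi_a$ project on the Fourier modes $0<|q|\le a$. Its rank is at most $Ca^dV$. Integrating (7) over a Gaussian $g$ with covariance $\Pi_a(-\Delta)/(4\beta)$ gives

$$
\mathbf E_{L,h}\exp\frac{\langle\Phi,\Pi_a(-\Delta)\Phi\rangle}{8\beta}\le2^{\operatorname{rank}\Pi_a/2}.\tag{12}
$$

Now construct a measure $\mathbf P'$ as follows. Sample $\omega$ from $P_k$, and the marks from their conditional law under $\mathbf P_{L_k,h}$. Choose the spins of the segments independently. An unmarked loop gets a fair spin. A segment with endpoints $z_1,z_2$, both directed into the segment, gets a spin of mean $\frac12(c(z_1)+c(z_2))$.

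By the formula for the distance to the next mark, $\mathbf E'[\Phi|\omega]=\bar Kc$. The bias costs entropy at most $\log2$ per mark, so $\operatorname{Ent}(\mathbf P'|\mathbf P_{L_k,h})\le CN$ for large $k$. The entropy inequality, (12) and Jensen's inequality give

$$
E_k\langle\bar Kc,\Pi_a(-\Delta)\bar Kc\rangle\le C(h+a^d)V .\tag{13}
$$

### 3.3 Self-averaging

Fix $p\in\mathbb R^d$ and choose dual-torus momenta $p_k\to\sqrt h\,p$. Let $\chi=1$; if $u=0$, allow also $\chi=o$. Put

$$
c=\chi e^{ip_k\cdot x},\qquad v=\bar Kc-E_{L_k,h}\bar Kc,\qquad\|v\|^2=V^{-1}E_k\sum_x|v(x)|^2 .
$$

Up to a sign, $\bar Kc(x)$ is $\beta e^{ip_k\cdot x}$ times the average of $\chi F_{h,p_k}$ over the directed points at $x$. Its mean is a multiple of $e^{ip_k\cdot x}$. For $\chi=o$ the mean vanishes, by the symmetry $(\tau,\varepsilon)\mapsto(-\tau,-\varepsilon)$. Also $|v|\le2\beta$.

Fix $R>|p|$. We estimate $\|A_rv\|^2$ in three ranges of frequencies.

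*Low frequencies, $|q|\le R\sqrt h$.* Let $b=\lfloor(R\sqrt h)^{-1}\rfloor$. In this range $|\hat A_b|$ is bounded below, so the contribution is at most $C\|A_bv\|^2\le CE_k|A_bv(0)|$.

Take $\lfloor L_k/b\rfloor^d$ disjoint cubes of side $b$. By translation invariance the last quantity is at most

$$
\frac CV\,E_k\max_\alpha\big(|\langle\alpha,\operatorname{Re}v\rangle|+|\langle\alpha,\operatorname{Im}v\rangle|\big),
$$

where $\alpha$ equals a constant $\pm1$ on each cube and vanishes elsewhere. For real $c'$ we have $\frac h2\langle\alpha,\bar Kc'\rangle=q_{(\alpha+c')/2}-q_{(\alpha-c')/2}$. Thus (11) applies with $|\mathcal C|\le4\cdot2^{V/b^d}$. As $k\to\infty$, the contribution is at most

$$
C\Big(\frac{\eta(h)+(hb^d)^{-1}}s+s\Big).
$$

Since $d\ge3$, we have $hb^d\to\infty$ as $h\downarrow0$. As $s$ is arbitrary, the contribution vanishes in this limit.

*Middle frequencies, $R\sqrt h<|q|\le r^{-1/2}$.* The mean of $\bar Kc$ has no component here. By (13), a shell $a/2<|q|\le a$ contributes at most $C(ha^{-2}+a^{d-2})$. The dyadic sum is at most $C(R^{-2}+r^{-(d-2)/2})$.

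*High frequencies, $|q|>r^{-1/2}$.* Here $|\hat A_r(q)|\le C/(r|q|)$, so the contribution is at most $C/r$.

Letting $R\to\infty$, we obtain

$$
\limsup_{h\downarrow0}\limsup_k\|A_rv\|^2\le Cr^{-1/2}.\tag{14}
$$

For fixed $h$, pass to a subsequence along which $E_{L_k,h}F_{h,p_k}(z_0)$ has a limit $\phi(h,p)$. Up to a uniformly small error, (5) depends only on a piece of loop of bounded length. With high probability that piece lies in a bounded box. We may therefore let $k\to\infty$ in (14).

The phase $e^{ip_k\cdot x}$ varies by $O(r|p|\sqrt h)$ over $B_r$. Finite loops contribute nothing as $h\downarrow0$, since $|F_{h,p}|\le\tanh(hl)$. If $1_\infty$ is the indicator of the infinite loops, it follows that

$$
\lim_{r\to\infty}\limsup_{h\downarrow0}E\Big|[\chi1_\infty F_{h,\sqrt hp}]_r-1_{\{\chi=1\}}\phi(h,p)\Big|=0 .
$$

By convexity, the limit points of $m_{L_k}(h)$ tend to $m$ as $h\downarrow0$. The case $p=0$ then identifies the density of the infinite loops, and (8) bounds $\phi$. Since $[o1_\infty]_r=0$, we arrive at the following statement.

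**Proposition 3.** *We have $E|[1_\infty]_r-m|\to0$. For $p\in\mathbb R^d$ put $F_h=F_{h,\sqrt hp}$. Then*

$$
\frac m{m+|p|^2}\le\liminf_{h\downarrow0}\widehat EF_h(z_0)\le\limsup_{h\downarrow0}\widehat EF_h(z_0)\le\frac2{m|p|^2}.\tag{15}
$$

*Moreover, for $\chi=1$, and also for $\chi=o$ if $u=0$,*

$$
\lim_{r\to\infty}\limsup_{h\downarrow0}E\Big|\big[\chi1_\infty\big(F_h-\widehat EF_h(z_0)\big)\big]_r\Big|=0 .\qquad\square
$$

## 4 Decoupling of past and future

Proposition 3 averages over the many loops that pass through a box. To return to a single loop we exchange its future with that of another loop. The argument adapts the idea behind the Lyons–Schramm theorem on indistinguishability of percolation clusters [12].

Let $F_n(\omega,z)$ be uniformly bounded, translation covariant functions that vanish on finite loops. We call $(F_n)$ an *end sequence* if

$$
F_n(\omega,z)-F_n(\omega\cup\xi,z')\to0\tag{16}
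$$

whenever $\xi$ is a finite, possibly empty, set of links and the infinite forward rays of $z$ in $\omega$ and of $z'$ in $\omega\cup\xi$ eventually coincide.

**Proposition 4.** *Let $(F_n)$ and $(G_n)$ be end sequences. Suppose that*

$$
\lim_{r\to\infty}\limsup_nE\big|[\chi F_n]_r\big|=0
$$

*for $\chi=1$, and also for $\chi=o$ if $u=0$. Then $\widehat E\big[F_n(z_0)G_n(\iota z_0)\big]\to0$.*

*Proof.* Every subsequence has a further subsequence with weak-$*$ limits

$$
F_n(\omega,z)G_n(\omega,\iota z)\to\Psi(\omega,z),\qquad
F_n(\omega,z')G_n(\omega,\iota z)\to\Psi_2(\omega,z,z')
$$

in $L^\infty(P\otimes dz)$ and $L^\infty(P\otimes dz\otimes dz')$. We take the first limit at $z_0$ and extend it by translation, so that $\Psi$ is covariant. It suffices to show that $\widehat E\Psi=0$.

By (16) with $\xi=\emptyset$, and by stationarity, $\Psi$ is invariant under the flow. We choose a version that is constant along each directed infinite loop.

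*Step 1: $\Psi$ is determined by the remote past.* Choose bounded covariant functions $g_i(\omega,z)$, each depending only on the links within a bounded distance of $z$, such that $\sum_i\widehat E|g_i-\Psi|<\infty$. By the ergodic theorem,

$$
\bar g_i(z)=\lim_{S\to\infty}\frac1S\int_{-S}^0g_i(Z_s(z))\,ds
$$

exists almost surely, and $\widehat E|\bar g_i-\Psi|\le\widehat E|g_i-\Psi|$. Hence, $P$-almost surely, $\Psi=\lim_i\bar g_i$ on every directed infinite loop. By insertion tolerance the same holds in $\omega\cup\xi$ for almost all $\xi$.

A ray eventually leaves every finite box. Thus $\bar g_i$ is affected neither by $\xi$ nor by a finite piece of the ray. For almost all $(\omega,\xi)$ we conclude that

$$
\Psi(\omega\cup\xi,z'')=\Psi(\omega,z)\tag{17}
$$

whenever the backward rays of $z''$ and $z$ eventually coincide.

*Step 2: exchanging the future.* Consider the set of $(\omega,z,z',\xi,z'')$ for which the loop of $z''$ in $\omega\cup\xi$ has the remote past of $z$ and the remote future of $z'$. On this set (16) gives

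$$
F_n(\omega,z')G_n(\omega,\iota z)-F_n(\omega\cup\xi,z'')G_n(\omega\cup\xi,\iota z'')\to0 .
$$

We take weak-$*$ limits for $P\otimes dz\otimes dz'\otimes\nu^{\otimes j}\otimes dz''$. The second term converges to $\Psi(\omega\cup\xi,z'')$, because by insertion tolerance the image of any integrable density under $(\omega,\xi)\mapsto\omega\cup\xi$ is absolutely continuous. With (17), we get $\Psi_2(\omega,z,z')=\Psi(\omega,z)$ almost everywhere on the set.

Suppose that $z,z'$ lie on different infinite loops and, if $u=0$, that $o(z)=o(z')$. Lemma 7 in the Appendix shows that the possible $(\xi,z'')$ have positive measure for some $j$. Therefore

$$
\Psi_2(\omega,z,z')=\Psi(\omega,z)\tag{18}
$$

for almost all such $(\omega,z,z')$.

*Step 3: averaging.* Put $\kappa=1_{\{u=0\}}$. Multiply (18) by $1+\kappa\,o(z)o(z')$, average $z,z'$ over $B_r$, and take expectations. Pairs on one loop cause an error $e_r$, and $e_r\to0$ by (9). Since $[o1_\infty]_r=0$,

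$$
E\big([\Psi]_r[1_\infty]_r\big)=\lim_nE\Big([F_n]_r[G_n\circ\iota]_r+\kappa[oF_n]_r[o\,(G_n\circ\iota)]_r\Big)+e_r .
$$

As $r\to\infty$, the right side tends to zero by hypothesis. The left side tends to $m^2\widehat E\Psi$ by Proposition 3. $\square$

## 5 Scaling limits

*Proof of Theorem 2(a).* Put $X^n_s=t_n^{-1/2}X_{st_n}$, and fix $\lambda>0$ and $p\in\mathbb R^d$. With $2h=\lambda/t_n$ and momentum $p/\sqrt{t_n}$, formula (5) becomes

$$
F_n(z_0)=\int_0^\infty\lambda e^{-\lambda s}e^{ip\cdot X^n_s}\,ds .
$$

By (15), applied at $p\sqrt{2/\lambda}$,

$$
\frac\lambda{\lambda+2|p|^2/m}\le\liminf_n\widehat EF_n\le\limsup_n\widehat EF_n\le\frac\lambda{m|p|^2}.\tag{19}
$$

Let $d_n(s)=\|1-e^{ip\cdot X^n_s}\|_{L^2(\widehat P)}$. Stationarity of the increments gives $d_n(s)\le d_n(s+s')+d_n(s')$. Square this, and integrate against $\lambda e^{-\lambda s'}ds'$ with $\lambda=1/s_0$. Since $\int_0^\infty\lambda e^{-\lambda s}d_n(s)^2ds=2(1-\widehat EF_n)$, the lower bound in (19) gives

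$$
\limsup_n\sup_{s\le s_0}d_n(s)^2\le Cs_0|p|^2/m .
$$

By the truncation inequality for characteristic functions, each $X^n_s$ is tight, and the processes are asymptotically equicontinuous in probability. A diagonal subsequence therefore converges in finite-dimensional distributions. The limit $Y$ is continuous in probability and has stationary increments.

Let $0=S_0<S_1<\dots<S_j$ have independent exponential gaps with arbitrary fixed rates. Fix $p_1,\dots,p_j\in\mathbb R^d$. On infinite loops define

$$
G_n(z)=E_S\exp\Big(\frac i{\sqrt{t_n}}\sum_{a=1}^jp_a\cdot\big(X_{S_at_n}(z)-X_{S_{a-1}t_n}(z)\big)\Big).
$$

This is an end sequence. Indeed, changing a finite initial piece of the ray shifts $S_1$ by $O(1/t_n)$, which changes its law by $o(1)$ in total variation. It also shifts the rescaled starting point by $O(t_n^{-1/2})$. For the same reason $1_\infty(F_n-\widehat EF_n)$ is an end sequence.

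Propositions 3 and 4 now give

$$
\widehat E\big[F_n(z_0)G_n(\iota z_0)\big]-\widehat EF_n(z_0)\,\widehat EG_n(\iota z_0)\to0 .
$$

Consider the joint characteristic function of $j+1$ consecutive increments of $Y$. By stationarity, the last display says that its Laplace transform in the $j+1$ durations factorises between the last increment and the first $j$. Continuity and uniqueness of Laplace transforms show that $Y$ has independent increments.

Thus $Y$ is a Lévy process. Its exponent $\psi$ is real by lattice symmetry, and

$$
\lim_n\widehat EF_n=\frac\lambda{\lambda+\psi(p)} .\tag{20}
$$

Comparing with (19), and letting $\lambda\downarrow0$ for the lower bound on $\psi$, proves (3). Every possible limit $Y_1$ has a density by (3), which gives (4). $\square$

*Proof of Theorem 2(b).* Let $\psi$ be any exponent obtained in (a). The Lévy–Khintchine formula and cubic symmetry give

$$
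\psi(p)=D_0|p|^2+\int(1-\cos p\cdot y)\,\mu(dy),
$$

where $\mu$ has cubic symmetry. Letting $|p|\to\infty$ and $p\to0$ in (3) yields

$$
m\le D_0\le D_0+\frac1{2d}\int|y|^2\mu(dy)\le\frac2m .
$$

For $a>0$ put

$$
D_a=D_0+\frac1{2d}\int_{|y|^2\le a}|y|^2\mu(dy),\qquad
J(a)=2\int\min\Big(\frac{|y|^4}a,\,a\Big)\mu(dy).
$$

Expand the cosine for $|y|^2\le a$ and bound it for $|y|^2>a$. This gives the first of the following relations, and Fubini's theorem gives the second:

$$
\sup_{|p|\le1}\big|a\psi(p/\sqrt a)-D_a|p|^2\big|\le J(a),\qquad
\int_0^\infty J(a)\frac{da}a=4\int|y|^2\mu(dy)\le\frac{16d}m .\tag{21}
$$

Define

$$
\delta(t)=\min_{D\in[m,2/m]}\ \sup_{|p|\le1}\Big|\widehat Ee^{ip\cdot X_t/\sqrt t}-e^{-D|p|^2}\Big|,
$$

and let $D(t)$ be the smallest minimiser. If $t_n$ produces the exponent $\psi$, then $X_{at_n}/\sqrt{at_n}$ converges to a law with exponent $a\psi(p/\sqrt a)$. Hence $\limsup_n\delta(at_n)\le J(a)$.

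Every sequence has such a subsequence, and $\delta\le2$. So (21) and Fatou's lemma imply

$$
\limsup_{t\to\infty}\int_t^{At}\delta(s)\frac{ds}s\le\frac{16d}m\qquad\text{for every }A>1 .\tag{22}
$$

The bound does not depend on $A$, so the logarithmic average of $\delta$ tends to zero. Consequently $\delta(t)\to0$ along a set $\mathcal T$ of logarithmic density one.

Take any sequence in $\mathcal T$ tending to infinity. Pass to a subsequence along which (a) holds and $D(t_n)\to D$. The characteristic function of $Y_1$ equals $e^{-D|p|^2}$ on the unit ball. A Gaussian law is determined by its moments, so $\psi(p)=D|p|^2$ everywhere. Thus $Y/\sqrt{2D}$ is standard Brownian motion. $\square$

## 6 Interpretation

The symmetry-breaking field acts as the Laplace variable for the length of a loop. By (6) and (20), the rescaled transverse two-point function has a single pole in this variable, at $\lambda=-\psi(p)$. Theorem 2 has two consequences of different scope.

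1. *All scales.* The size exponent of the infinite loops is $\frac12$, without logarithmic correction, and their increments are asymptotically independent. The only assumption on the temperature is $m>0$.

2. *Almost all scales.* A jump at one scale adds to the diffusion constant at larger scales. Bogoliubov's inequality bounds the total that can be added, which is the content of (22). At the remaining scales the cubic symmetry of the lattice is enlarged to full rotation invariance.

This falls short of the full invariance principle. The errors in Sections 3 and 4 tend to zero without a rate, so we cannot exclude a slow drift of $D(t)$ interrupted by rare scales with jumps. We also have no tightness in the uniform topology.

One scalar limit would remove the first defect. Suppose that $\widehat E\cos(p\cdot X_t/\sqrt t)$ converges for a single $p\ne0$. Then $a\psi(p/\sqrt a)$ depends neither on $a$ nor on the subsequence. Its limits as $a\to0$ and $a\to\infty$ differ by $\frac{|p|^2}{2d}\int|y|^2\mu(dy)$. Hence $\mu=0$, and Theorem 2(b) holds at all scales with a constant $D$.

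## Appendix

### A Concentration from the Lee–Yang theorem

Let $c$ be real with $|c|\le1$. In the real eigenbasis of $\sigma^1$, in which $T$ and $Q$ keep their form, put

$$
\sigma^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
B_x=\begin{pmatrix}0&c(x,-)\\c(x,+)&0\end{pmatrix}.
$$

Replace $h\sigma^1_x$ in (1) by $h(\sigma^1_x+tB_x)$, and call the partition function $Z(t)$. In the loop expansion, $2\cosh(h|\gamma|)$ is replaced by the trace of the ordered exponential of this matrix along $\gamma$, transposed on downward stretches. Let $W_\omega(t)$ be the product over loops of the ratios of new to old weights. Then $E_{L,h}W_\omega(t)=Z(t)/Z(0)$.

The next lemma is a form of the Lee–Yang theorem of Asano [13] and Suzuki–Fisher [14]; see Dunlop [15] for complex transverse fields. We include the proof.

**Lemma 5.** *For $h>0$ and complex $|t|<1$, neither $Z(t)$ nor $W_\omega(t)$ vanishes.*

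*Proof.* Associate with a tensor $M_{i_1\dots i_n}$, $i_j\in\{0,1\}$, the polynomial $\sum M_{i_1\dots i_n}z_1^{i_1}\cdots z_n^{i_n}$. Asano's lemma states that if $a+bz+b'w+a'zw\ne0$ for $|z|<r_1$, $|w|<r_2$, then $a+a'\zeta\ne0$ for $|\zeta|<r_1r_2$. So contracting two indices preserves the absence of zeros when $r_1r_2>1$.

Consider first a one-site factor $\exp(sh(\sigma^1+tB_x))$ with $s>0$. Under this flow the ratio $\zeta$ of the second to the first component of a vector satisfies

$$
\dot\zeta=h\big(t\,c(x,+)-2\zeta-t\,c(x,-)\zeta^2\big).
$$

On $|\zeta|=1$ we have $\operatorname{Re}(\dot\zeta/\zeta)\le-2h(1-|t|)<0$. The factor therefore maps $(1,w)$, $|w|\le1$, to a non-zero multiple of $(1,\zeta)$ with $|\zeta|<1$. Its polynomial has no zero in the closed unit bidisc, and so none in a slightly larger one. The same holds for its transpose. Since $W_\omega$ is obtained by contracting such factors, it does not vanish.

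For $a\ge0$, the polynomial of $1+aT$ is

$$
(1+z_1w_1)(1+z_2w_2)+a(1+z_1w_2)(1+z_2w_1).
$$

A zero in the open unit polydisc would give $g(z_1)=-a\,g(z_2)$ for $g(z)=(1+zw_1)/(1+zw_2)$. This is impossible, because $g$ maps the unit disc to a convex set that omits zero. The polynomial of $1+aQ$ is obtained by exchanging $z_2$ and $w_2$.

Use a Trotter approximation of $Z(t)$ in which a one-site factor separates any two consecutive two-site factors at each site. Asano's lemma shows that it does not vanish. Hurwitz's theorem and $Z(0)>0$ finish the proof. $\square$

**Corollary 6.** *With $N=\beta hV$ and $q_c=\frac h2\langle c,Kc\rangle$,*

$$
E_{L,h}\exp\big(s(q_c-E_{L,h}q_c)\big)\le e^{8Ns^2}\qquad\text{for real }|s|\le\tfrac12 .
$$

*Proof.* The matrices $B_x$ are off-diagonal, so $W_\omega$ is a power series in $s=t^2$ with real coefficients.

At first order in $s$, one loop changes from the state $\sigma^1=1$ to the state $\sigma^1=-1$ at some $z$, and changes back at $Z_{s'}(z)$. The relative weight is $h\,c(z)\,w_l(s')\,c(\iota Z_{s'}(z))$. Integrating over one orientation of each loop gives $W_\omega=1+sq_c+O(s^2)$.

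The coefficients are dominated by those for $c=1$. Therefore, for $|s|<1$,

$$
|W_\omega|\le\prod_\gamma\frac{\cosh\big(h|\gamma|\sqrt{1+|s|}\big)}{\cosh(h|\gamma|)}\le e^N .
$$

By Lemma 5, both $\log W_\omega$ and $\log E_{L,h}W_\omega$ are analytic in $|s|<1$. They vanish at zero and have real part at most $N$. Carathéodory's inequality bounds their Taylor coefficients by $2N$. For $|s|\le\frac12$ it follows that

$$
|\log W_\omega-sq_c|\le4N|s|^2,\qquad|\log E_{L,h}W_\omega-sE_{L,h}q_c|\le4N|s|^2 .
$$

For real $s$ of either sign, $W_\omega$ is positive. Combining the two estimates proves the claim. $\square$

### B Joining two rays

**Lemma 7.** *Let the links of $\omega$ have distinct times. Let $z,z'$ lie on different infinite loops and not at endpoints of links. If $u=0$, assume $o(z)=o(z')$. Then, for some $j$, there is a set of $\xi$ of positive $\nu^{\otimes j}$-measure for which $\omega\cup\xi$ has a directed loop with the remote past of $z$ and the remote future of $z'$.*

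*Proof.* Orient every vertical line so that $o=o(z)$. Neighbouring lines then have opposite directions. Call a finite path *admissible* if it follows this orientation, avoids all endpoints of links of $\omega$, and makes finitely many horizontal nearest-neighbour hops at distinct times.

There is an admissible path from the position of $z$ to that of $z'$. To see this, take a cube $B$ of side at least three containing both sites. Each time has a neighbourhood $I$ in which at most one link touches $B$. Removing the endpoints of that link leaves a connected set $B'$ with sites of both parities. Within $B'\times I$ one can move up, down and sideways, so any point can be reached from any other. Finitely many overlapping intervals $I$ cover $\mathbb T$, and these paths can be concatenated.

Now concatenate the past of $z$, the admissible path and the future of $z'$. The two rays are disjoint. Erasing cycles leaves a self-avoiding two-sided path with the same remote past and future.

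At each remaining hop insert a bar if the path reverses its vertical direction, and a cross otherwise. For $u>0$ both types have positive intensity. For $u=0$ both rays follow the chosen orientation, so only bars are needed.

The path visits the endpoints of each new link only while making that hop. It is therefore a loop of $\omega\cup\xi$. This remains true under small changes of the hop times, so the set of such $\xi$ has positive measure. $\square$
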